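\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mand}{\qquad\text{and}\qquad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Large Primes in Cubic Fields]{Splitting of Large Primes in Cubic Fields of Small Discriminant}
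\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the three unramified splitting types of a prime $p$ occur with the expected frequencies among cubic fields of discriminant up to $X$, as soon as $X\ge p^{4/5+\eps}$. The known uniform versions of the Davenport--Heilbronn theorem require $X\ge p^{2+\eps}$. The gain is due to a new bound on short sums over binary cubic forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $\cK^\pm(X)$ be the set of isomorphism classes of cubic fields $K$ whose discriminant satisfies $0<\pm D_K\le X$.

A prime $p\nmid D_K$ is totally split, partially split or inert in $K$. We denote these splitting types by $(111)$, $(12)$ and $(3)$, and put
$$
\delta_{(111)}=1/6,\qquad \delta_{(12)}=1/2,\qquad \delta_{(3)}=1/3.
$$
For a set $\cK$ of cubic fields, let $N(\cK;p,\fs)$ count the fields in $\cK$ in which $p$ has type $\fs$. We ask how small $X$ can be, in terms of $p$, for the formula
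\begin{equation}
\label{eq:equi}
N(\cK^\pm(X);p,\fs)=(\delta_\fs+o(1))\,\#\cK^\pm(X),\qquad p\to\infty,
\end{equation}
to hold.

Davenport and Heilbronn~\cite{DH} have shown that $\#\cK^\pm(X)$ is asymptotic to a positive multiple of $X$, and that for a \emph{fixed} $p$ the type $\fs$ has density $\delta_\fs/(1+p^{-1}+p^{-2})$. Versions of this result which are uniform in $p$ are needed in the study of low-lying zeros~\cite{CFLS,SST} and of torsion in class groups~\cite{EPW}.

Taniguchi and Thorne~\cite{TT} evaluate $N(\cK^\pm(X);p,\fs)$, with a secondary term, up to an error $O(p^{8/9}X^{7/9+\eps})$. This gives~\eqref{eq:equi} for $X\ge p^{4+\eps}$. Bhargava, Taniguchi and Thorne~\cite{BTT} reduce the error to $O(p^{2/3}X^{2/3+\eps})$, which gives~\eqref{eq:equi} for
\begin{equation}
\label{eq:old}
X\ge p^{2+\eps}.
\end{equation}
To our knowledge, this is the widest range in which~\eqref{eq:equi} has been established for all three types. The computations of Cho, Fiorilli, Lee and S\"odergren~\cite{CFLS} suggest that $X\ge p^\eps$ should be enough.

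The exponent in~\eqref{eq:old} is a natural barrier. Fields in $\cK^\pm(X)$ correspond to binary cubic forms with coefficients typically of size $X^{1/4}$. At $X=p^2$ this size is $p^{1/2}$, which is the limit of the P\'olya--Vinogradov method.

The type $(12)$ is special, since it is detected by the Legendre symbol of the discriminant. For character sums with a form in four variables, the general bound of Pierce and Xu~\cite{PX} is nontrivial on cubes of side $p^{2/5+\eps}$, which corresponds to
\begin{equation}
\label{eq:PX}
X\ge p^{8/5+\eps}.
\end{equation}
Such sums, however, do not separate the types $(111)$ and $(3)$.

Here we replace both~\eqref{eq:old} and~\eqref{eq:PX} by
\begin{equation}
\label{eq:new}
X\ge p^{4/5+\eps}.
\end{equation}
Thus $p$ may exceed every discriminant in the family. The coefficients of the forms may be of size about $p^{1/5}$, which is also below the Burgess length $p^{1/4}$.

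We use shifts by products, as in the work of Burgess~\cite{Bur}. The version with two parameters goes back to Karatsuba~\cite{Kar}, Friedlander and Iwaniec~\cite{FI} and Fouvry and Michel~\cite{FM}; see also~\cite{HB}, and~\cite{ShSh} for the arrangement of the H\"older inequality used below. The complete sums are treated by the moment method of Xu~\cite{Xu}, which has been extended to trace functions in~\cite{FKMS}. Our main observation is that a line of cubic forms along which only the last coefficient varies is described modulo $p$ by just two parameters, while a cube of side $B\le p^{1/4}$ supplies about $B^5$ different values of this pair.

\subsection{Main results}

Throughout, $p\ge5$ is a prime. We write $f=(a,b,c,d)$ for the form $au^3+bu^2v+cuv^2+dv^3$, whose discriminant is
$$
\disc f=b^2c^2-4ac^3-4b^3d-27a^2d^2+18abcd.
$$
For a nonzero form $f$ over $\F_p$, let $\tau(f)+1$ be the number of its distinct zeros in $\mathbb P^1(\F_p)$, and put $\tau(0)=0$. We call a function $\varphi$ \emph{admissible} if
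$$
\varphi(f)=\tau(f)\qquad\text{or}\qquad \varphi(f)=\chi(\disc f),
$$
where $\chi$ is a nontrivial multiplicative character modulo $p$. In both cases $|\varphi|\le2$. Integral forms are reduced modulo $p$ before $\varphi$ is applied.

The constants implied by $O$, $\ll$ and $\gg$ may depend on the parameters $r$ and $\eps$. A factor $B^{o(1)}$ in an upper bound means that the bound holds with $O_\theta(B^\theta)$ in its place, for every $\theta>0$.

Our basic estimate concerns the sums
$$
W_\varphi(B,L;k)=\sum_{|a|,|b|,|c|\le B}\ \max_{d\in\Z}\ \max_{1\le L_0\le L}\left|\sum_{n=1}^{L_0}\varphi(a,b,c,d+kn)\right|.
$$

\begin{theorem}
\label{thm:box}
Let $\varphi$ be admissible, and let $k$ and $L$ be integers with $p\nmid k$ and $1\le L\le\min\{B,p-1\}$. For every fixed integer $r\ge1$ we have
$$
W_\varphi(B,L;k)\le B^{3+o(1)}L\left(\frac{p^{1/r}(p+B^4)}{B^3L^2}\right)^{1/(4r+1)}.
$$
\end{theorem}

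For $L=B$ and large $r$, this is nontrivial once $B\ge p^{1/5+\eps}$.

For a cubic field $K$ we define $\varphi(K)$ in the corresponding way. It is either the number of primes of $K$ of residue degree one above $p$, minus $1$, or it is $\chi(D_K)$. Let $\cK_0^\pm(X)$ consist of those $K\in\cK^\pm(X)$ for which $D_K$ is a fundamental discriminant.

\begin{theorem}
\label{thm:fields}
Let $0<\eps\le1/5$ and $X\ge p^{4/5+\eps}$, and let $\cK$ be one of the sets $\cK^\pm(X)$ and $\cK_0^\pm(X)$. For every admissible $\varphi$ we have
$$
\sum_{K\in\cK}\varphi(K)\ll Xp^{-\eps^2/110}.
$$
\end{theorem}

This leads to~\eqref{eq:equi} in the range~\eqref{eq:new}, with a power saving.

\begin{theorem}
\label{thm:split}
With $\eps$, $X$ and $\cK$ as in Theorem~\ref{thm:fields}, for each of the three types $\fs$ we have
$$
N(\cK;p,\fs)=\delta_\fs\,\#\cK+O\left(Xp^{-\eps^2/110}\right).
$$
\end{theorem}

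The families $\cK_0^\pm(X)$ give an application to quadratic fields. For a fundamental discriminant $D$, let $h_3(D)$ be the order of the $3$-torsion subgroup of the class group of $\Q(\sqrt D)$.

\begin{cor}
\label{cor:class}
Fix $\eps>0$ and $e\in\{-1,1\}$, and let $p\to\infty$ with $X\ge p^{4/5+\eps}$. The mean value of $h_3(D)$ over the fundamental discriminants with
$$
0<\pm D\le X\mand \left(\frac Dp\right)=e
$$
tends to $4/3$ for positive $D$ and to $2$ for negative $D$.
\end{cor}

\begin{rem}
Since $h_3(D)$ is either $1$ or at least $3$, the class number is prime to $3$ for a proportion at least $5/6+o(1)$ of these real fields and at least $1/2+o(1)$ of these imaginary fields. In particular, there is an imaginary quadratic field with $|D|\ll p^{4/5+\eps}$ and class number prime to $3$ in which $p$ splits, and another in which $p$ is inert.
\end{rem}

\begin{rem}
We have not optimised the constant $110$. The saving is small, and the error term of~\cite{BTT} is better when $X$ is substantially larger than $p^2$. The expected range $X\ge p^\eps$ remains open.
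\end{rem}

\section{Background on Complete Sums and Cubic Forms}

\subsection{Stratification of point counts}

The following lemma converts a moment estimate over all extensions of $\F_p$ into a bound which holds at most points of a small box. The idea is due to Xu~\cite{Xu}; see~\cite{FK} for earlier stratification theorems. We prove the version we need.

Let $Y_1,\dots,Y_s$ be affine schemes of finite type with morphisms $\pi_j:Y_j\to\A^n_\Z$, and let $e_1,\dots,e_s\in\Z$. For a prime power $q$ and $\bz\in\F_q^n$, put
\begin{equation}
\label{eq:count}
S_q(\bz)=\sum_{j=1}^s e_j\,\#\pi_j^{-1}(\bz)(\F_q).
\end{equation}

\begin{lemma}
\label{lem:strat}
Let $1\le r\le n$, and suppose that
\begin{equation}
\label{eq:hyp}
\sum_{\bz\in\F_q^n}S_q(\bz)^{2r}\ll q^{n+2r}
\end{equation}
for all prime powers $q$ coprime to $6$. Then for $1\le Z\le p$ we have $S_p(\bz)\ll p$ for all but $O(Z^{n-r})$ integer points $\bz\in[1,Z]^n$. The implied constants do not depend on $p$ or $Z$.
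\end{lemma}

\begin{proof}
We may ignore finitely many primes $p$. Take $\ell=2$ and fix an isomorphism between $\overline\Q_\ell$ and $\mathbb C$. The sheaves $R^i\pi_{j!}\overline\Q_\ell$ on $\A^n_{\Z[1/2]}$ are constructible, commute with base change and vanish for large $i$. Hence, for a suitable even integer $N$, the scheme $\A^n_{\Z[1/N]}$ is a disjoint union of finitely many locally closed subschemes on which all these sheaves are lisse, each smooth of constant relative dimension over $\Z[1/N]$.

Modulo $p$, the pieces of relative dimension at most $n-r$ lie in a variety of dimension at most $n-r$ and of bounded degree. By the B\'ezout inequality, this variety contains $O(Z^{n-r})$ points of the box.

Now let $U$ be a connected component of the reduction modulo $p$ of any other piece, so that $h=\dim U>n-r$. By the Grothendieck trace formula, $S_q$ is given on $U(\F_q)$ by the trace of Frobenius on a virtual sheaf
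$$
\sum_i n_i[\cG_i].
$$
Here the $\cG_i$ are pairwise nonisomorphic irreducible lisse sheaves on $U$, the $n_i$ are nonzero integers, and $\sum_i|n_i|\operatorname{rank}\cG_i\ll1$. By the results of Deligne~\cite[Th\'eor\`emes~3.3.1 and~3.4.1]{Del}, each $\cG_i$ is pure of integer weight. If the sum is empty, then $S_p$ vanishes on $U(\F_p)$. Otherwise, let $w$ be the largest weight which occurs. It is enough to show that $w\le2$.

For this we fix $p$ and let $q=p^\nu\to\infty$, so the constants in the rest of the proof may depend on $p$. Let $S_q^*$ be the contribution to $S_q$ of the sheaves of weight $w$. Then $q^{-w}|S_q^*|^2$ is the trace function of $\sum_{i,j}n_in_j[\cG_i\otimes\cG_j^\vee]$, where only sheaves of weight $w$ are included. The trace formula and Deligne's bound on weights give
$$
q^{-h-w}\sum_{\bz\in U(\F_q)}|S_q^*(\bz)|^2=\sum_\alpha m_\alpha\alpha^\nu+O(q^{-1/2}).
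$$
The $\alpha$ are the eigenvalues of Frobenius on the spaces
$$
H_c^{2h}\left(U_{\overline\F_p},\cG_i\otimes\cG_j^\vee\right)(h).
$$
They have modulus $1$, and $m_\alpha$ is the sum of the multiplicities of $\alpha$ in these spaces, weighted by $n_in_j$.

The last space is dual to $H^0(U_{\overline\F_p},\cG_i^\vee\otimes\cG_j)$. A tensor product of irreducible representations in characteristic zero is semisimple, so Frobenius acts semisimply on this $H^0$, with fixed space $\operatorname{Hom}(\cG_i,\cG_j)$. Thus $m_1=\sum_i n_i^2\ge1$, the sum being over the sheaves of weight $w$. Averaging over $\nu$ and using $S_q-S_q^*\ll q^{(w-1)/2}$, we find infinitely many $q$ with
$$
\sum_{\bz\in U(\F_q)}S_q(\bz)^2\ge q^{h+w}/2.
$$
Since $\#U(\F_q)\ll q^h$, the H\"older inequality shows that for these $q$ the sum in~\eqref{eq:hyp} is $\gg q^{h+rw}$. Therefore $rw\le n-h+2r<3r$, and so $w\le2$.
\end{proof}

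\subsection{Lines of cubic forms and their moments}

For an admissible function $\varphi$ we define
$$
\Phi(\kappa,\lambda)=\varphi(\kappa,0,-3,\lambda),\qquad \kappa\in\F_p^*,\ \lambda\in\F_p.
$$
We note that
\begin{equation}
\label{eq:Q}
\disc(\kappa,0,-3,\lambda+z)=-27\kappa^2Q_{\kappa,\lambda}(z),
\quad Q_{\kappa,\lambda}(z)=(z+\lambda)^2-\frac4\kappa.
\end{equation}
The monic polynomial $Q_{\kappa,\lambda}$ has two distinct roots and determines the pair $(\kappa,\lambda)$.

\begin{lemma}
\label{lem:normal}
Let $a,b,c,d,w\in\F_p$ and $H=b^2-3ac$, and assume that $aHw\ne0$. Put
$$
\kappa=\frac{729a^4w^2}{H^3}\mand
\lambda=\frac1w\left(d+\frac{2b^3-9abc}{27a^2}\right).
$$
There is a complex number $\vartheta$ with $|\vartheta|=1$ such that
$$
\varphi(a,b,c,d+wz)=\vartheta\,\Phi(\kappa,\lambda+z),\qquad z\in\F_p.
$$
\end{lemma}

\begin{proof}
With $\mu=9aw/H$ and $u=\mu s-b/(3a)$ we have
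$$
au^3+bu^2+cu+d+wz=w\left(\kappa s^3-3s+\lambda+z\right).
$$
The two cubics have the same number of roots in $\F_p$, and neither form vanishes at infinity. Their discriminants differ by the factor $w^4\mu^{-6}$, which does not depend on $z$.
\end{proof}

For every $\kappa\in\F_p^*$ we have
\begin{equation}
\label{eq:complete}
\sum_{\lambda\in\F_p}\Phi(\kappa,\lambda)\ll p^{1/2}.
\end{equation}
Indeed, for $\varphi=\tau$ the sum vanishes, because each $s\in\F_p$ is a root for exactly one $\lambda$. In the other case we apply~\eqref{eq:Q} and the Weil bound, see~\cite[Chapter~11]{IK}.

We also need cancellation in $\kappa$ and $\lambda$ simultaneously.

\begin{lemma}
\label{lem:moment}
For a fixed integer $r\ge1$ and any integer $Z$ with $1\le Z\le p$, we have
$$
\sum_{\kappa\in\F_p^*}\sum_{\lambda\in\F_p}\left|\sum_{z=1}^Z\Phi(\kappa,\lambda+z)\right|^{4r}\ll Z^{4r}p+Z^{3r}p^2.
$$
\end{lemma}

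\begin{proof}
First let $\varphi(f)=\chi(\disc f)$. By~\eqref{eq:Q} and positivity, the moment is at most
$$
\sum_{z_1,\dots,z_{4r}=1}^Z\ \sum_Q\ \prod_{i=1}^{2r}\chi(Q(z_i))\overline\chi(Q(z_{2r+i})),
$$
where $Q$ runs through all monic quadratic polynomials in $\F_p[T]$. Suppose that some value occurs exactly once among $z_1,\dots,z_{4r}$. Then the product, as a function of $Q$, is a nonprincipal Dirichlet character of $\F_p[T]$ to a modulus of degree at most $4r$. By Weil's theorem, its $L$-function is a polynomial of degree less than $4r$ whose inverse roots have modulus at most $p^{1/2}$, see~\cite{Ros}. The sum over $Q$ is the coefficient of degree two in this polynomial, and hence is $O(p)$. There are $O(Z^{2r})$ remaining tuples, and each contributes at most $p^2$. This settles the first case.

Now let $\varphi=\tau$. The definition of $\Phi$ makes sense over every $\F_q$ with $\gcd(q,6)=1$. For $\bz\in\F_q^{4r}$ we put
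$$
S_q(\bz)=\sum_{\kappa\in\F_q^*}\sum_{\lambda\in\F_q}\ \prod_{i=1}^{4r}\Phi(\kappa,\lambda+z_i).
$$
Expanding the product shows that $S_q$ has the shape~\eqref{eq:count}, with one scheme for each $I\subseteq\{1,\dots,4r\}$, given by
$$
\kappa\ne0,\qquad \kappa s_i^3-3s_i+\lambda+z_i=0,\quad i\in I.
$$
The moment in question is the sum of $S_p(\bz)$ over $\bz\in[1,Z]^{4r}$, and trivially $S_p(\bz)\ll p^2$. By Lemma~\ref{lem:strat} with $n=4r$, it remains to prove that
\begin{equation}
\label{eq:6r}
\sum_{\bz\in\F_q^{4r}}S_q(\bz)^{2r}\ll q^{6r}.
\end{equation}

The left-hand side of~\eqref{eq:6r} equals
\begin{equation}
\label{eq:swap}
\sum_{\substack{\kappa_1,\dots,\kappa_{2r}\in\F_q^*\\ \lambda_1,\dots,\lambda_{2r}\in\F_q}}
\left(\sum_{z\in\F_q}\ \prod_{j=1}^{2r}\Phi(\kappa_j,\lambda_j+z)\right)^{4r}.
\end{equation}
Write $Q_j=Q_{\kappa_j,\lambda_j}$. If the product $Q_1\cdots Q_{2r}$ has no simple root in $\overline\F_q$, then its radical has degree at most $2r$. There are $O(q^{2r})$ possible radicals, and each has $O(1)$ monic quadratic divisors. So there are $O(q^{2r})$ such tuples, and they contribute $O(q^{6r})$ to~\eqref{eq:swap}.

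For any other tuple, some $Q_j$ has a root $z_0$ which is not a root of any $Q_i$ with $i\ne j$. Consider the polynomials
$$
P_i(s)=\kappa_is^3-3s+\lambda_i+z,\qquad i=1,\dots,2r,
$$
over $\overline\F_q(z)$, and let $G\subseteq \mathfrak S_3^{2r}$ be the Galois group of the compositum of their splitting fields. Each $P_i$ is irreducible, and by~\eqref{eq:Q} its discriminant is not a square. Thus $G$ maps onto each factor $\mathfrak S_3$.

At $z_0$ the discriminant of $P_j$ has a simple zero, while the other discriminants do not vanish. The inertia group at $z_0$ therefore contains an element which is a transposition in the $j$th coordinate and trivial in all others. Its conjugates in $G$ generate the whole $j$th factor. Consequently, the tensor product of the two-dimensional irreducible representations of the $2r$ factors has no nonzero $G$-invariant vector.

For all but at most $4r$ values $z\in\F_q$, the product in~\eqref{eq:swap} is the trace of the Frobenius element at $z$ in this tensor product. The compositum has degree at most $6^{2r}$, is tamely ramified, and has at most $4r+1$ branch points, so its genus is $O(1)$. The Riemann hypothesis for the corresponding Artin $L$-function, see~\cite[Chapter~9]{Ros}, shows that the sum over $z$ is $O(q^{1/2})$. These tuples contribute $O(q^{4r}\cdot q^{2r})$ to~\eqref{eq:swap}, which proves~\eqref{eq:6r}.
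\end{proof}

\subsection{Counting solutions to some equations and congruences}

For integers $a\ne0$ and $H$, let
$$
R(a,H)=\#\{(b,c)\in\Z^2:\ |b|,|c|\le B,\ b^2-3ac=H\}.
$$

\begin{lemma}
\label{lem:R}
We have
$$
\sum_{1\le|a|\le B}\ \sum_{H\in\Z}R(a,H)^2\le B^{3+o(1)}.
$$
\end{lemma}

\begin{proof}
The sum counts the solutions to $b_1^2-b_2^2=3a(c_1-c_2)$. If $b_1=\pm b_2$, then $c_1=c_2$, which gives $O(B^3)$ solutions. Otherwise we fix $b_1$, $b_2$ and $c_1$, and the divisor bound leaves $B^{o(1)}$ choices for $a$ and $c_2$.
\end{proof}

Let $J(B,Y)$ count the solutions to
$$
a_1^4y_1^2H_2^3\equiv a_2^4y_2^2H_1^3\pmod p
$$
in integers coprime to $p$ with $|a_i|\le B$, $1\le y_i\le Y$ and $|H_i|\le4B^2$.

\begin{lemma}
\label{lem:J}
For $1\le Y\le B$ we have
$$
J(B,Y)\le B^{3+o(1)}Y\left(1+B^4/p\right).
$$
\end{lemma}

\begin{proof}
For a multiplicative character $\psi$ modulo $p$, let $U_1(\psi)$, $U_2(\psi)$ and $U_3(\psi)$ be the sums of $\psi$ over the ranges of $a_i$, $y_i$ and $H_i$, respectively. We write $\langle\,\cdot\,\rangle$ for the average over all $\psi$. By orthogonality,
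$$
J(B,Y)=\left\langle|U_1(\psi^4)|^2\,|U_2(\psi^2)|^2\,|U_3(\psi^3)|^2\right\rangle.
$$
For $j\le4$ the map $\psi\mapsto\psi^j$ has fibres of size at most $4$, so the H\"older inequality gives
$$
J(B,Y)\ll\left\langle|U_1|^8\right\rangle^{1/4}\left\langle|U_2|^8\right\rangle^{1/4}\left\langle|U_3|^4\right\rangle^{1/2}.
$$
Each of the three averages counts pairs of products which are congruent modulo $p$, and all these products are nonzero integers of size $O(B^4)$. Once the factors of the first product are fixed, the second product has $O(1+B^4/p)$ possible values, each with $B^{o(1)}$ factorisations. The factors of the first product can be chosen in $O(B^4)$, $O(Y^4)$ and $O(B^4)$ ways, respectively, and the bound follows.
\end{proof}

\subsection{Cubic fields and reduced forms}
\label{sec:forms}

We use the following classical facts, see~\cite{DH} and~\cite[Sections~2--4]{BST}.

Isomorphism classes of orders in cubic fields correspond bijectively to $\GL_2(\Z)$-classes of irreducible integral binary cubic forms. The correspondence preserves discriminants, and the stabiliser of an irreducible form has order $1$ or $3$. The order fails to be maximal at a prime $\ell$ exactly when its form $f$ lies in certain residue classes modulo $\ell^2$, and then $\ell^2\mid\disc f$. If $f$ corresponds to the maximal order of $K$, then the factorisation of $p$ in $K$ matches that of $f$ modulo $p$. In particular, $\varphi(K)=\varphi(f)$.

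We also need the uniformity estimate of Belabas, Bhargava and Pomerance~\cite{BBP}, see also~\cite{BTT}.

\begin{lemma}
\label{lem:unif}
For a squarefree integer $m\ge1$, there are at most $Xm^{-2+o(1)}$ classes of irreducible integral binary cubic forms $f$ with $|\disc f|\le X$ and $m^2\mid\disc f$.
\end{lemma}

To a real form $f=(a,b,c,d)$ with $\disc f\ne0$ we attach a point $\omega(f)$ of the upper half-plane. If $\disc f<0$, it is a root of $f(u,1)$. If $\disc f>0$, it is a root of the Hessian
$$
(b^2-3ac)u^2+(bc-9ad)u+(c^2-3bd),
$$
whose discriminant is $-3\disc f$. For $g\in\SL_2(\R)$ we have $\omega(f\circ g)=g^{-1}\omega(f)$.

We call $f$ \emph{reduced} if $\omega(f)$ lies in the standard fundamental domain of $\SL_2(\Z)$, taken so that it contains exactly one point of each orbit and has real parts in $[-1/2,1/2)$.

\begin{lemma}
\label{lem:reduced}
Let $X,V\ge1$.
\begin{itemize}
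\item[(i)] Every $\GL_2(\Z)$-class of irreducible integral forms contains at least one and at most $12$ reduced forms. All but $O(X^{1/2})$ of the classes with $|\disc f|\le X$ contain exactly four.
\item[(ii)] A reduced form with $|\disc f|\le X$ and $\im\omega(f)\le V$ has all its coefficients of size $O(X^{1/4}V^{3/2})$.
\item[(iii)] There are $O(X/V)$ reduced irreducible integral forms with $|\disc f|\le X$ and $\im\omega(f)>V$.
\end{itemize}
\end{lemma}

\begin{proof}
The forms $f_0$ with $\omega(f_0)=i$ are the nonzero forms
$$
(u^2+v^2)(\alpha u+\beta v)\mand \alpha(u^3-3uv^2)+\beta(v^3-3u^2v).
$$
Their discriminants are $-4(\alpha^2+\beta^2)^2$ and $108(\alpha^2+\beta^2)^2$, so their coefficients are $O(|\disc f_0|^{1/4})$. If $\omega(f)=\xi+it$, then
$$
f(u,v)=f_0\left(t^{-1/2}(u-\xi v),\,t^{1/2}v\right)
$$
for such a form $f_0$ with the same discriminant. Hence, if $|\disc f|\le X$ and $\xi\ll t$, then
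\begin{equation}
\label{eq:sizes}
\begin{aligned}
a&\ll X^{1/4}t^{-3/2},&\qquad b&\ll X^{1/4}t^{-1/2},\\
c&\ll X^{1/4}t^{1/2},& d&\ll X^{1/4}t^{3/2}.
\end{aligned}
\end{equation}
Reduced forms have $|\xi|\le1/2$ and $t\ge\sqrt3/2$, which gives~(ii).

The stabiliser of an irreducible form has odd order, so it lies in $\SL_2(\Z)$. Each class therefore splits into two $\SL_2(\Z)$-classes. Each of these contains exactly two reduced forms $\pm f$, unless $\omega(f)$ is one of the two elliptic points, in which case it contains at most six. The forms with a given value of $\omega(f)$ lie in two planes. By~\eqref{eq:sizes}, the elliptic points thus account for $O(X^{1/2})$ integral forms. This proves~(i).

Finally, let $T\ge1$, and consider the reduced irreducible integral forms $f$ with $|\disc f|\le X$ and $T<\im\omega(f)\le2T$. The forms $f(u+jv,v)$ with integers $0\le j\le T$ are distinct for distinct pairs $(f,j)$. They have $a\ne0$ and satisfy~\eqref{eq:sizes} with $T$ in place of $t$. If any such form exists, all four bounds in~\eqref{eq:sizes} are $\gg1$, and so the box they define contains $O(X)$ integer points. Hence there are $O(X/T)$ forms $f$. Summing over $T=V,2V,4V,\dots$ gives~(iii).
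\end{proof}

\begin{lemma}
\label{lem:reducible}
At most $B^{3+o(1)}$ integral forms with coefficients in $[-B,B]$ are reducible over $\Q$.
\end{lemma}

\begin{proof}
There are $O(B^3)$ forms with $ad=0$. Any other reducible form has a zero $(u,v)\in\Z^2$ with $u\mid d$ and $v\mid a$, and $c$ is determined by $a$, $b$, $d$, $u$ and $v$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:box}}

Put
$$
\Delta=\frac{p^{1/r}(p+B^4)}{B^3L^2}\mand \eta=\Delta^{1/(4r+1)}.
$$
The bound is trivial for $\Delta>1$, so we assume that $\Delta\le1$. As $L\le B$, we then have $\eta\ge\Delta\ge p^{1/r}/L$. Hence the integers
$$
Z=\lfloor p^{1/r}\rfloor\mand Y=\lfloor\eta L/Z\rfloor
$$
satisfy $1\le Y\le L<p$ and $\eta L/2\le YZ\le\eta L$.

Write $H=b^2-3ac$, so that $|H|\le4B^2$. If $p\mid aH$, then either $p\mid a$, or $c$ is determined modulo $p$ by $a$ and $b$. Thus
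\begin{equation}
\label{eq:degenerate}
\#\{(a,b,c)\in\Z^3\cap[-B,B]^3:\ p\mid aH\}\ll B^2(1+B/p).
\end{equation}
These triples contribute $O(B^3)=O(B^3L\eta)$ to $W_\varphi(B,L;k)$.

Let $\cP$ be the set of pairs $(a,H)$ which arise from the other triples, so $\#\cP\ll B^3$. For each $(a,H)\in\cP$ we choose integers $b,c\in[-B,B]$ with $b^2-3ac=H$, an integer $d$ and a length $L_0\le L$ which maximise
$$
\left|\sum_{n=1}^{L_0}\varphi(a,b,c,d+kn)\right|,
$$
and we denote the maximum by $M(a,H)$. From now on $b$, $c$, $d$ and $L_0$ are functions of $(a,H)$. The Cauchy inequality and Lemma~\ref{lem:R} give
\begin{equation}
\label{eq:WM}
W_\varphi(B,L;k)\le B^{3/2+o(1)}\Biggl(\sum_{(a,H)\in\cP}M(a,H)^2\Biggr)^{1/2}+O(B^3L\eta).
\end{equation}

Replacing $n$ by $n+yz$, where $1\le y\le Y$ and $1\le z\le Z$, changes the sum which defines $M(a,H)$ by $O(YZ)$. We average over $y$ and $z$, and apply Lemma~\ref{lem:normal} with $w=ky$ and with $d+kn$ in place of $d$. This yields
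\begin{equation}
\label{eq:shift}
M(a,H)\le\frac1Y\sum_{y=1}^Y\sum_{n=1}^L|F(\kappa,\lambda)|+O(\eta L),
\end{equation}
where
$$
F(\kappa,\lambda)=\frac1Z\sum_{z=1}^Z\Phi(\kappa,\lambda+z)
$$
and
\begin{equation}
\label{eq:param}
\kappa=\frac{729k^2a^4y^2}{H^3},\qquad
\lambda=\frac1{ky}\left(d+kn+\frac{2b^3-9abc}{27a^2}\right).
\end{equation}

Let $\rho(\kappa,\lambda)$ be the number of quadruples $(a,H,y,n)$ which are sent to $(\kappa,\lambda)\in\F_p^*\times\F_p$ by~\eqref{eq:param}. Squaring~\eqref{eq:shift} and using the Cauchy inequality, we obtain
\begin{equation}
\label{eq:M2}
\sum_{(a,H)\in\cP}M(a,H)^2\ll\frac LY\sum_{\kappa,\lambda}\rho(\kappa,\lambda)|F(\kappa,\lambda)|^2+B^3L^2\eta^2.
\end{equation}

Suppose that two quadruples have the same image. The equality of the values of $\kappa$ is the congruence counted by $J(B,Y)$. Given a solution to it and the first value of $n$, the equality of the values of $\lambda$ determines the second value of $n$, because $L<p$. By Lemma~\ref{lem:J}, we therefore have
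$$
\sum_{\kappa,\lambda}\rho(\kappa,\lambda)\ll B^3YL,\qquad
\sum_{\kappa,\lambda}\rho(\kappa,\lambda)^2\le B^{3+o(1)}YL\left(1+\frac{B^4}p\right).
$$
Since $Z^r\gg p$, Lemma~\ref{lem:moment} gives
$$
\sum_{\kappa,\lambda}|F(\kappa,\lambda)|^{4r}\ll p.
$$
The H\"older inequality now shows that
\begin{align*}
\sum_{\kappa,\lambda}\rho\,|F|^2
&\le\Biggl(\sum_{\kappa,\lambda}\rho\Biggr)^{1-1/r}
\Biggl(\sum_{\kappa,\lambda}\rho^2\Biggr)^{1/(2r)}
\Biggl(\sum_{\kappa,\lambda}|F|^{4r}\Biggr)^{1/(2r)}\\
&\le B^{3+o(1)}YL\left(\frac{p+B^4}{B^3YL}\right)^{1/(2r)}.
\end{align*}
By the choice of $Y$, the last fraction is $O(\Delta/\eta)=O(\eta^{4r})$. So~\eqref{eq:M2} becomes
$$
\sum_{(a,H)\in\cP}M(a,H)^2\le B^{3+o(1)}L^2\eta^2,
$$
and the theorem follows from~\eqref{eq:WM}. \qed

\subsection{Proof of Theorem~\ref{thm:fields}}

As $\#\cK\ll X$, we may assume that $p$ is large in terms of $\eps$. Put
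\begin{equation}
\label{eq:choice}
\gamma=\eps^2/105,\qquad V=p^\gamma,\qquad B=CX^{1/4}V^{3/2},
\end{equation}
where $C\ge1$ exceeds the implied constant in Lemma~\ref{lem:reduced}(ii). Then
$$
B\ge p^{1/5+\eps/4}\mand B^4\ll XV^6.
$$
Let $\cR$ be the set of reduced integral forms with $0<\pm\disc f\le X$ and $\im\omega(f)\le V$. It is contained in $[-B,B]^4$.

If $\cK=\cK^\pm(X)$, we call a form \emph{bad} at a prime $\ell$ when it lies in one of the residue classes modulo $\ell^2$ described in Section~\ref{sec:forms}. If $\cK=\cK_0^\pm(X)$, we call $f$ bad at an odd prime $\ell$ when $\ell^2\mid\disc f$, and bad at $2$ when $\disc f\equiv0,4\pmod{16}$. An order with fundamental discriminant is maximal. So in both cases $\cK$ corresponds to the classes of irreducible forms with $0<\pm\disc f\le X$ which are bad at no prime.

For a squarefree $m$, let $\cR_m$ be the set of $f\in\cR$ which are bad at every prime divisor of $m$. This condition depends only on $f$ modulo $4m^2$, and it implies that $m^2\mid\disc f$. By Lemma~\ref{lem:reduced} and inclusion--exclusion with the M\"obius function $\mu$,
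$$
4\sum_{K\in\cK}\varphi(K)=\sum_{m\ge1}\mu(m)\sum_{\substack{f\in\cR_m\\ f\text{ irreducible}}}\varphi(f)+O\left(X/V+X^{1/2}\right).
$$
By Lemmas~\ref{lem:unif} and~\ref{lem:reduced}(i), the terms with $m>V$ contribute at most $XV^{-1+o(1)}$. By Lemma~\ref{lem:reducible}, dropping the irreducibility condition in the other terms costs
$$
O\left(VB^{7/2}\right)=O\left(XV^7p^{-1/10}\right)=O(X/V).
$$
Hence
\begin{equation}
\label{eq:sieve}
\sum_{K\in\cK}\varphi(K)\ll\sum_{m\le V}\mu(m)^2|\Sigma_m|+Xp^{-\gamma+o(1)},
\qquad \Sigma_m=\sum_{f\in\cR_m}\varphi(f).
\end{equation}

Fix a squarefree $m\le V$ and put $k=4m^2$, so that $p\nmid k$ and $k\le4V^2\le B$. The inequalities which define $\cR$ describe a fixed semialgebraic set in the variables $a,b,c,d,X,V$. Thus, for given $a$, $b$ and $c$, they confine $d$ to a union of $O(1)$ intervals. It follows that the set of $d$ with $(a,b,c,d)\in\cR_m$ is a disjoint union of $O(k)$ arithmetic progressions with difference $k$, each with $O(B/k)$ terms.

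Suppose first that $B>p^{3/2}$. If $p\nmid a(b^2-3ac)$, we cut each progression into complete periods and a remainder. By Lemma~\ref{lem:normal} and~\eqref{eq:complete}, the sum over $d$ is then
$$
O\left(Bp^{-1/2}+kp\right)=O\left(V^2Bp^{-1/2}\right).
$$
Using~\eqref{eq:degenerate} for the other triples, we obtain $\Sigma_m\ll V^2B^4p^{-1/2}$. So the sum over $m$ in~\eqref{eq:sieve} is $O(XV^9p^{-1/2})=O(X/V)$.

Now suppose that $B\le p^{3/2}$. We choose
$$
L=\min\left\{\left\lfloor\frac B{4V^2}\right\rfloor,\,p-1\right\}\mand r=\lceil2/\eps\rceil.
$$
Since $kL\le B$, for each $(a,b,c)$ the progressions can be cut into $O(B/L)$ pieces in total, each with at most $L$ terms. Theorem~\ref{thm:box} gives
$$
\Sigma_m\ll\frac BL\,W_\varphi(B,L;k)\le B^4\Delta^{1/(4r+1)}p^{o(1)},
\qquad \Delta=\frac{p^{1/r}(p+B^4)}{B^3L^2}.
$$
If $L=p-1$, then $\Delta\ll p^{1/r-2}B\le p^{1/r-1/2}$. Otherwise, recalling that $\eps\le1/5$, we have
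$$
\Delta\ll p^{1/r}V^4\left(pB^{-5}+B^{-1}\right)\ll p^{1/r+4\gamma-5\eps/4}.
$$
As $1/r\le\eps/2$ and $4\gamma\le\eps/20$, in both cases $\Delta\ll p^{-7\eps/10}$. Moreover, $4r+1\le9/\eps$. The sum over $m$ in~\eqref{eq:sieve} is therefore at most
$$
XV^7p^{-7\eps^2/90+o(1)}=Xp^{-\eps^2/90+o(1)}.
$$

In either range of $B$, the right-hand side of~\eqref{eq:sieve} is at most $Xp^{-\eps^2/105+o(1)}$, which proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:split}}

We keep the notation~\eqref{eq:choice}, and first count the fields in which $p$ ramifies. If $p\mid\disc f$, then either $p\mid a$, or $d$ lies in at most two residue classes modulo $p$ determined by $a$, $b$ and $c$. So $[-B,B]^4$ contains $O(B^3(1+B/p))$ such forms. By Lemma~\ref{lem:reduced},
\begin{equation}
\label{eq:ram}
\#\{K\in\cK:\ p\mid D_K\}\ll XV^6p^{-1/5}+X/V\ll Xp^{-\gamma}.
\end{equation}

Let $\sigma(K)$ be the Legendre symbol of $D_K$ modulo $p$. For the types $(111)$, $(12)$ and $(3)$, the pair $(\sigma(K),\tau(K))$ equals $(1,2)$, $(-1,0)$ and $(1,-1)$, respectively. Hence, on the fields with $p\nmid D_K$, the indicator functions of the three types are
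$$
\frac{1+\sigma+2\tau}6,\qquad\frac{1-\sigma}2,\qquad\frac{1+\sigma-\tau}3.
$$
Both $\sigma$ and $\tau$ are admissible. Summing over $K\in\cK$ and applying Theorem~\ref{thm:fields} together with~\eqref{eq:ram} completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:class}}

We may assume that $\eps\le1/5$. Below, $D$ runs through the fundamental discriminants with $0<\pm D\le X$, whose number is asymptotic to $3X/\pi^2$.

We split these discriminants into residue classes modulo $16$, detect squarefree numbers with the M\"obius function, and apply the P\'olya--Vinogradov inequality. This gives
$$
\sum_D\left(\frac Dp\right)\ll\sum_{m\ge1}\min\left\{\frac X{m^2},\,p^{1/2}\log p\right\}\ll X^{1/2}p^{1/4}\log p=o(X).
$$
Only $O(X/p)$ of the $D$ are divisible by $p$. Thus a proportion $1/2+o(1)$ of them have Legendre symbol $e$.

By class field theory, there are exactly $(h_3(D)-1)/2$ cubic fields of discriminant $D$, see~\cite{DH}. Hence Theorem~\ref{thm:split} with $\cK=\cK_0^\pm(X)$ yields
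$$
\sum_{D:\ (D/p)=e}\left(h_3(D)-1\right)=\frac12\sum_D\left(h_3(D)-1\right)+o(X).
$$
So the condition $(D/p)=e$ changes the mean value of $h_3(D)$ by $o(1)$. By the theorem of Davenport and Heilbronn~\cite{DH}, the unrestricted mean value tends to $4/3$ for positive $D$ and to $2$ for negative $D$. \qed

\end{document}
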